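\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\hX}{{\hat X}}
\newcommand{\bS}{{\overline S}}
\newcommand{\bV}{{\overline{\mathbb V}}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\cl}{\operatorname{cl}}
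\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cont}{{\rm cont}}

\title[Chern classes of flat automorphic bundles]
{Chern classes of flat automorphic bundles on toroidal compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a toroidal compactification of an arbitrary Shimura variety, we show that the canonical extensions of flat automorphic bundles have torsion Chern classes in continuous $\ell$-adic cohomology, of order bounded independently of $\ell$. If the group is of type $A$, $B$, $C$ or $D^{\RR}$ and the Galois action on its Dynkin diagram is abelian, we show that the classes vanish already in the rational Chow groups, as conjectured by Esnault--Harris and Wedhorn--Ziegler.
\end{abstract}

\maketitle

\section*{Introduction}

Let $Y$ be a smooth projective variety over a number field $k$, and let $E$ be a vector bundle on $Y$ with an integrable connection which has logarithmic poles and nilpotent residues along a normal crossings divisor $D$. The classes $c_n(E)$, $n\ge 1$, are zero in rational Betti cohomology \cite[App.~B]{EV86}. Two finer invariants remain. One is the class in the rational Chow group. The other is its image in continuous cohomology $H^{2n}_{\cont}(Y,\QQ_\ell(n))$ \cite{Jan88}, which has components in $H^i(k,H^{2n-i}(Y_{\bar k},\QQ_\ell(n)))$ for $i=1,2$. For $D$ empty and $n\ge 2$, Beilinson's conjectures imply that both are zero; see \cite[Intro.]{EH17}.

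\medskip

Shimura varieties provide a natural test. Let $(G,X)$ be a Shimura datum and let $\bS$ be a toroidal compactification of ${}_KS(G,X)$. A representation $V$ of $G_{\CC}$ defines a flat automorphic bundle. Its canonical extension $\bV$ to $\bS$ is a bundle of the above kind, and $\bS$ and $\bV$ have models over a number field (\cite{Pin90}, \cite{Har89}). The following conjecture is due to Esnault and Harris \cite[Conj.~1.10, Claim~1.11]{EH17}; the formulation on $\bS$ is that of Wedhorn and Ziegler \cite[Intro.]{WZ23}.

\begin{conj}\label{conj}
One has $c_n(\bV)=0$ in $CH^n(\bS)_{\QQ}$ for all $n\ge 1$.
\end{conj}

It is known for Siegel modular varieties (\cite{vdG99}, \cite[Thm.~1.1]{EV02}). The main theorem of Esnault and Harris \cite[Thm.~0.2]{EH17} gives the vanishing in continuous $\ell$-adic cohomology when ${}_KS(G,X)$ is projective. Their proof rests on the action of the Hecke algebra, which is not available on a fixed toroidal compactification. The non-compact case is raised in \cite[Intro.]{EH19}, where it is shown, for data of Hodge type, that the $\ell$-adic Chern classes over $\bar\QQ_p$ descend to the minimal compactification. Again for Hodge type, Wedhorn and Ziegler \cite{WZ23} prove the analogue of Conjecture~\ref{conj} in characteristic $p$, and deduce from it an $\ell$-adic vanishing statement in characteristic $0$. Specialization at a place of good reduction, however, controls a class only over the local field at that place. A function field analogue is treated in \cite{FYZ26}.

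\medskip

Our first result removes the projectivity hypothesis from the theorem of Esnault and Harris, with no condition on $G$, and is uniform in $\ell$.

\begin{thm}\label{thm:l}
Let $\bS$ be a toroidal compactification of any Shimura variety ${}_KS(G,X)$, let $V$ be a representation of $G_{\CC}$, and fix models of $\bS$ and $\bV$ over a number field $k\subset\CC$. There is an integer $N\ge 1$ such that $\bS$ extends to a smooth projective scheme $\mathcal S$ over $\CO_k[1/N]$, the bundle $\bV$ extends to $\mathcal S$, and
$$N\cdot c_n(\bV)=0\quad\text{in}\quad H^{2n}_{\cont}(\mathcal S[1/\ell],\ZZ_\ell(n))$$
for all $n\ge 1$ and all primes $\ell$. In particular $c_n(\bV)=0$ in $H^{2n}_{\cont}(\bS_k,\QQ_\ell(n))$.
\end{thm}

Our second result is Conjecture~\ref{conj} itself for a large class of Shimura varieties, compact or not. The types are those of \cite[2.3.8]{Del79}.

\begin{thm}\label{thm:chow}
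Assume that every $\QQ$-simple factor of the adjoint datum of $(G,X)$ is of type $A$, $B$, $C$ or $D^{\RR}$, and that $\Gal(\bar\QQ/\QQ)$ acts on the Dynkin diagram of $G$ through an abelian quotient. Then Conjecture~\ref{conj} holds for every representation of $G_{\CC}$.
\end{thm}

The hypotheses hold for the orthogonal groups of signature $(n,2)$ over $\QQ$, for the unitary groups of any signature attached to a CM field which is abelian over $\QQ$, and for the Hilbert--Siegel and quaternionic Shimura varieties of a real abelian field.

\begin{cor}\label{cor:taut}
Under the hypotheses of Theorem~\ref{thm:chow}, the Chern classes of the canonical extensions of all automorphic bundles generate a subring of $CH(\bS)_{\QQ}$ isomorphic to $H^{*}(\hX,\QQ)$, where $\hX$ is the compact dual of $X$.
\end{cor}

Thus Hirzebruch--Mumford proportionality holds modulo rational equivalence. For instance, on the Picard modular surfaces covered by the theorem, the identity $c_1^2=3c_2$ for the logarithmic Chern classes holds in $CH_0(\bS)_{\QQ}$.

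\medskip

Theorem~\ref{thm:l} is proved by induction on the dimension. On a boundary divisor, the class of $\bV$ comes from a smaller locally symmetric variety. A cohomology class which vanishes on the boundary and is Hecke invariant is represented by an invariant form (Proposition~\ref{prop:rigid}); this follows from an averaging argument and needs no automorphic forms. Invariant forms are detected by multiplication with algebraic cycles, and here we use the dimension argument of \cite[Section~3]{EH17}, which goes back to Raskind \cite{Ras95}.

For Theorem~\ref{thm:chow} we use abelian schemes with an automorphism of finite order. Esnault and Viehweg \cite{EV02} treat the automorphism $-1$. In the absence of degenerate fibers, the computation for an arbitrary order, by means of Dirichlet $L$-values, is due to Maillot and R\"ossler \cite{MR18}. To reach the boundary we extend the theorem on alternating sums of Gau{\ss}--Manin bundles (\cite[Thm.~4.1]{EV02}, \cite{IS07}) to open fibers and to coefficients of finite order (Theorem~\ref{thm:GM}).

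\medskip

We do not prove Conjecture~\ref{conj} in full. Remark~\ref{rmk:left} describes what is missing.

\subsection*{Conventions}
Varieties are over $\CC$ unless a base is indicated, and from now on Chow groups have rational coefficients. A {\it pair} $(Y,D)$ is a smooth connected projective variety with a simple normal crossings divisor, possibly empty. A morphism of pairs $(Y',D')\to(Y,D)$ is a morphism $Y'\to Y$ sending $Y'\setminus D'$ to $Y\setminus D$. As in \cite{EH17}, we assume that $K$ is neat and that the maximal $\RR$-split torus of the center of $G$ is $\QQ$-split. Toroidal compactifications are smooth and projective, with simple normal crossings boundary.

\section{Automorphic vector bundles and toroidal compactifications}

\subsection{Review of canonical extensions}\label{review}

Let $(Y,D)$ be a pair, and let $\VV$ be a complex local system on $Y\setminus D$ with unipotent monodromy around the components of $D$. Its {\it canonical extension} $\bV$ is the unique extension of $\VV\otimes\CO$ to a vector bundle on $Y$ on which the connection has logarithmic poles with nilpotent residues \cite[II.5.2]{Del70}. The functor $\VV\mapsto\bV$ is exact. It commutes with tensor operations and with pullback by morphisms of pairs.

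By a {\it locally symmetric variety} we mean a quotient $S=\Gamma\backslash X^+$. Here $X^+$ is the symmetric space, assumed hermitian, of a connected semisimple group $\CG$ over $\QQ$, and $\Gamma\subset\CG(\QQ)$ is a neat arithmetic subgroup acting holomorphically. We allow $X^+$ to be a point. A representation $V$ of $\CG_{\CC}$ defines a local system $\VV$ on $S$. It has unipotent monodromy along the boundary $D$ of any toroidal compactification $\bS$, and $\bV$ is the canonical extension in the sense of automorphic bundles (\cite[Section~3]{Mum77}, \cite[Section~4]{Har89}).

The components of ${}_KS(G,X)$ are of this form, with $\CG=G^{\rm der}$. Indeed they are quotients of a component of $X$ by neat arithmetic subgroups of $G(\QQ)$. By the assumption on the center, the image of such a subgroup in $G/G^{\rm der}$ is finite, hence trivial by neatness. So it suffices to study locally symmetric varieties. In this section we fix $S\subset\bS$ and $V$, and we put $d=\dim S$.

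\subsection{Restriction to the boundary}

\begin{prop}\label{prop:boundary}
Let $Z$ be an irreducible component of $D$. There are a locally symmetric variety $S_1$ with $\dim S_1<d$, a toroidal compactification $\bS_1$, a representation $V_1$ of the group of $S_1$, a smooth projective variety $Z'$, a birational morphism $Z'\to Z$ and a morphism $Z'\to\bS_1$, such that the pullbacks of $\bV$ and $\bV_1$ have the same class in $K_0(Z')$.
\end{prop}

\begin{proof}
Let $Z^\circ$ be the complement in $Z$ of the other components of $D$. We recall its description from \cite[Chap.~III, Sections~4--5]{AMRT10}. The divisor $Z$ is attached to a proper rational boundary component $F$ of $X^+$ and to a ray of the cone decomposition. Let $P\subset\CG$ be the parabolic subgroup normalizing $F$, let $U$ be the center of its unipotent radical $R_uP$, and let $P'$ be the centralizer of $U$ in $P$. The ray is spanned by a rational element $\nu$ of the open self-adjoint cone $C(F)\subset{\rm Lie}\,U(\RR)$. The group $M=P'/R_uP$ is reductive, and $M(\RR)^+$ maps onto ${\rm Aut}(F)^+$ with compact kernel. The open subset $X(F)=U(\CC)\cdot X^+$ of the compact dual is contractible, and has an equivariant, $U(\CC)$-invariant, holomorphic projection to $F$. If $\Gamma_\nu\subset\Gamma\cap P(\QQ)$ is the stabilizer of the ray, then
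$$Z^\circ=\Gamma_\nu\backslash X(F)/\exp(\CC\nu).$$
A punctured tubular neighborhood of $Z^\circ$ in $\bS$ is a punctured disc bundle in the $\CC^\times$-bundle $\Gamma_\nu\backslash X(F)\to Z^\circ$. Its fundamental group is thus $\Gamma_\nu\subset\Gamma$.

The image of $\Gamma_\nu$ in ${\rm Aut}(C(F))$ preserves a lattice and fixes an interior point. It is therefore finite, and trivial by neatness. So $\Gamma_\nu=\Gamma\cap P'(\QQ)$. Let $\CG_1$ be the derived group of $M^0$; its symmetric space is $F$. As $M/\CG_1$ has a compact group of real points, neatness shows again that the image $\Gamma_1$ of $\Gamma_\nu$ in $M$ lies in $\CG_1(\QQ)$. It is a neat arithmetic subgroup. Put $S_1=\Gamma_1\backslash F$. The projection induces a holomorphic map $f:Z^\circ\to S_1$, which is algebraic by \cite{Bor72}.

In local coordinates with $D=\{t_1\cdots t_a=0\}$ and $Z=\{t_1=0\}$, the connection on $\bV$ is $d+\sum\nu_j\,dt_j/t_j$, with constant commuting nilpotent matrices $\nu_j$. Hence the kernels of the powers of the residue along $Z$ filter $\bV|_Z$ by subbundles. The residue is zero on the graded pieces, so these inherit logarithmic connections on $(Z,Z\setminus Z^\circ)$, with nilpotent residues. They are thus the canonical extensions of the local systems on $Z^\circ$ given by the action of $\Gamma_\nu$ on the subquotients $\ker\nu^j/\ker\nu^{j-1}$ of $V$.

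These subquotients are algebraic representations of $P'$. The sum $V_1$ of all their Jordan--H\"older factors is a representation of $M$, which we restrict to $\CG_1$. By exactness of the canonical extension,
$$[\bV|_Z]=[\overline{f^*\VV_1}]\quad\text{in }K_0(Z).$$
It remains to blow up $Z$ outside $Z^\circ$ so that $f$ extends to a morphism of pairs with target $\bS_1$.
\end{proof}

\subsection{Hecke operators}

Put $\CG(\QQ)^+=\CG(\QQ)\cap\CG(\RR)^+$. For $g\in\CG(\QQ)^+$ let $S_g=(\Gamma\cap g^{-1}\Gamma g)\backslash X^+$, and let
$$\pi_{1,g},\ \pi_{2,g}:S_g\to S$$
be induced by the identity of $X^+$ and by $g$. These are finite \'etale local isometries for the invariant metric. Comparing volumes shows that they have the same degree $\delta_g$. We choose a smooth projective compactification $\bS_g$ of $S_g$, with simple normal crossings boundary, to which they extend as morphisms $\bar\pi_{i,g}:\bS_g\to\bS$. The action of $g$ on $V$ identifies $\pi_{1,g}^*\VV$ with $\pi_{2,g}^*\VV$. Consequently
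\begin{equation}\label{hecke}
\bar\pi_{1,g}^*\bV\cong\bar\pi_{2,g}^*\bV.
\end{equation}

\subsection{Invariant classes in cohomology}

Let $I^*$ be the algebra of $\CG(\RR)^+$-invariant complex differential forms on $X^+$, viewed as forms on $S$. It is isomorphic to the cohomology of the compact dual, and is generated by the Chern forms of homogeneous hermitian bundles. Mumford proves that a polynomial in these Chern forms defines a closed current on $\bS$, which represents the same polynomial in the Chern classes of the canonical extensions \cite[Thms.~1.4, 3.1 and proof of Thm.~3.2]{Mum77}. So every $\eta\in I^q$ has a class $[\eta]\in H^q(\bS,\CC)$ which lies in the $\CC$-span of the algebraic classes, and
\begin{equation}\label{mumford}
[\eta]\cdot[\beta]=\int_S\eta\wedge\beta
\end{equation}
whenever $\beta$ is a closed smooth $(2d-q)$-form on $\bS$ or an element of $I^{2d-q}$.

\begin{prop}\label{prop:rigid}
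Let $x\in H^q(\bS,\QQ)$ satisfy
\begin{itemize}
\item[(a)] $x$ restricts to $0$ on every irreducible component of $D$;
\item[(b)] $\bar\pi_{1,g}^*x=\bar\pi_{2,g}^*x$ for all $g\in\CG(\QQ)^+$.
\end{itemize}
Then $x=[\eta]$ for some $\eta\in I^q$. If moreover $x$ is orthogonal to the algebraic classes of degree $2d-q$, then $x=0$.
\end{prop}

\begin{proof}
By (a) and \cite[Prop.~8.2.7]{Del74}, $x$ restricts to $0$ on $D$. It is thus represented by a closed smooth form $\alpha_0$ with compact support in $S$. Norms will be taken in the invariant metric. Let $\mathcal C$ be the convex set of closed smooth $q$-forms $\alpha$ with compact support in $S$ which represent $x$ on $\bS$ and satisfy $\sup|\alpha|\le\sup|\alpha_0|$.

The operator $T_g=\delta_g^{-1}\pi_{2,g*}\pi_{1,g}^*$ preserves closed forms with compact support, and increases neither the sup norm nor the $L^2$ norm. For $\alpha\in\mathcal C$ and a closed smooth $(2d-q)$-form $\beta$ on $\bS$, (b) gives
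$$\int_ST_g\alpha\wedge\beta=\delta_g^{-1}\,\bar\pi_{1,g}^*x\cdot\bar\pi_{2,g}^*[\beta]=x\cdot[\beta].$$
So $T_g\mathcal C\subset\mathcal C$. As in the proof of the mean ergodic theorem, let $\eta$ be the unique element of least norm in the $L^2$ closure of $\mathcal C$. Then $T_g\eta=\eta$ for all $g$, whence
$$\langle\pi_{1,g}^*\eta,\pi_{2,g}^*\eta\rangle=\delta_g\|\eta\|^2=\|\pi_{1,g}^*\eta\|^2=\|\pi_{2,g}^*\eta\|^2.$$
It follows that $\pi_{1,g}^*\eta=\pi_{2,g}^*\eta$. The lift of $\eta$ to $X^+$ is therefore invariant under $\CG(\QQ)^+$, which is dense in $\CG(\RR)^+$ by real approximation. Thus $\eta\in I^q$.

Choose $\alpha_j\in\mathcal C$ converging to $\eta$ almost everywhere. On a chart $(\Delta^*)^a\times\Delta^{d-a}\subset S$ around a point of $\bS$, the Schwarz lemma bounds the invariant metric by a constant multiple of the Poincar\'e metric. So the $\alpha_j$ are uniformly bounded in the Poincar\'e metric. On a smaller polydisc, $\beta$ is bounded in that metric too, and the Poincar\'e volume is finite. Dominated convergence now gives
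$$x\cdot[\beta]=\lim_j\int_S\alpha_j\wedge\beta=\int_S\eta\wedge\beta.$$
By \eqref{mumford} and Poincar\'e duality, $x=[\eta]$.

For the last assertion, the form $*\bar\eta$ is invariant, so its class is a combination of algebraic classes. Hence $\|\eta\|^2=x\cdot[*\bar\eta]=0$ by \eqref{mumford}.
\end{proof}

\section{Chern classes in continuous $\ell$-adic cohomology}

It is convenient not to fix fields of definition. For a smooth projective complex variety $Y$ put
$$\bH^m(Y,n)=\varinjlim_R\Big(\prod_\ell H^m_{\cont}(Y_{R[1/\ell]},\ZZ_\ell(n))\Big)\otimes\QQ.$$
Here $R$ runs through the finitely generated subrings of $\CC$ which contain a fixed one over which $Y$ has a smooth projective model. Any two models agree for large $R$, and $\bH$ is a contravariant functor of $Y$. Bounds uniform in $\ell$ will come from the fact that we tensor with $\QQ$ after taking the product.

Every vector bundle on $Y$ is defined over some $R$. The isomorphism $K_0(Y)_{\QQ}\cong CH(Y)$ and the \'etale Chern character therefore define a homomorphism of graded rings
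$$\cl:CH(Y)\to\bigoplus_n\bH^{2n}(Y,n).$$
It commutes with pullback and sends Chern classes to Chern classes.

The Leray spectral sequences of the structure maps $s:Y_R\to\Spec R$ yield a spectral sequence converging to $\bH^{p+q}(Y,n)$, with
\begin{equation}\label{leray}
E_2^{p,q}=\varinjlim_R\Big(\prod_\ell H^p_{\cont}(\Spec R[1/\ell],R^qs_*\ZZ_\ell(n))\Big)\otimes\QQ.
\end{equation}
Call a $\QQ$-linear map $H^q(Y,\QQ(n))\to H^{q'}(Y',\QQ(n'))$ {\it equivariant} if, for some $R$ and all $\ell$, its $\QQ_\ell$-linear extension commutes with $\pi_1(\Spec R[1/\ell])$. The torsion subgroup of $H^*(Y,\ZZ)$ is finite, so in \eqref{leray} the sheaves may be replaced by their torsion free quotients. A nonzero integer multiple of an equivariant map preserves the Betti lattices, and hence defines maps of these sheaves for all $\ell$ at once. Thus $E_2^{p,q}$ is an additive functor of $H^q(Y,\QQ(n))$ with respect to equivariant maps.

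In particular the hard Lefschetz theorem and the primitive decomposition hold on $E_2$. By Deligne's argument \cite[Thm.~1.5]{Del68}, the spectral sequence degenerates. So $\bH^{2n}(Y,n)$ has a finite filtration $F^\bullet$ with ${\rm gr}^p_F=E_2^{p,2n-p}$.

By an {\it operator} on $Y$ we mean a finite sum $u(x)=\sum_ja_j\cdot f_j^*x$. Here $Y'$ is a smooth connected projective variety, the $f_j:Y'\to Y$ are morphisms, and the $a_j$ lie in $CH^r(Y')$ for a fixed $r$. An operator acts on Chow groups, on Betti cohomology and on $\bH$. It commutes with $\cl$ and respects $F^\bullet$. On ${\rm gr}_F$ it acts through its action on Betti cohomology, which is equivariant.

\begin{lem}\label{lem:detect}
Let $z\in CH^n(Y)$ be homologically trivial. Let $(u_i)$ be a family of operators on $Y$ with $\cl(u_i(z))=0$ for all $i$. Assume that, for every $q<2n$, no nonzero element of $H^q(Y,\QQ)$ is killed by all the $u_i$. Then $\cl(z)=0$.
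\end{lem}

\begin{proof}
Homological triviality gives $\cl(z)\in F^1$. Suppose that $\cl(z)\in F^p$ with $1\le p\le 2n$, and put $q=2n-p$. Finitely many of the $u_i$, with targets $Y_i$ and degrees $r_i$, define an injection
$$u:H^q(Y,\QQ(n))\to H'=\bigoplus_iH^{q+2r_i}(Y_i,\QQ(n+r_i)).$$
It is an equivariant morphism of Hodge structures of weight $-p$. Choose an ample class on each $Y_i$. The Lefschetz decomposition and the cup product define a polarization $H'\otimes H'\to\QQ(p)$, which is equivariant. Its restriction to the Hodge substructure ${\rm Im}(u)$ is non-degenerate. Orthogonal projection thus provides an equivariant left inverse of $u$, and so $u$ is injective on $E_2^{p,q}$. As $u$ kills the image of $\cl(z)$ in $E_2^{p,q}$, we obtain $\cl(z)\in F^{p+1}$. Since $F^{2n+1}=0$, the lemma follows.
\end{proof}

\begin{thm}\label{thm:vanl}
Let $\bS$ be a toroidal compactification of a locally symmetric variety with group $\CG$, and let $V$ be a representation of $\CG_{\CC}$. Then $\cl(\ch_n(\bV))=0$ for all $n\ge1$.
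\end{thm}

\begin{proof}
We use induction on $d=\dim\bS$, the case $d=0$ being trivial. The class $z=\ch_n(\bV)$ is homologically trivial by \cite[App.~B]{EV86}. Consider the following operators on $\bS$:
\begin{itemize}
\item[1)] the pullback to the variety $Z'$ of Proposition~\ref{prop:boundary}, for each component $Z$ of $D$;
\item[2)] $\bar\pi_{1,g}^*-\bar\pi_{2,g}^*$, for $g\in\CG(\QQ)^+$;
\item[3)] multiplication by $a$, for $a\in CH^r(\bS)$ and $r>d-n$.
\end{itemize}
For those in 1), $\cl(u(z))=0$ by Proposition~\ref{prop:boundary} and the induction hypothesis. Those in 2) kill $z$ by \eqref{hecke}. Those in 3) kill $z$ because $CH^{n+r}(\bS)=0$.

Let $q<2n$, and let $x\in H^q(\bS,\QQ)$ be killed by all these operators. Pullback from $Z$ to $Z'$ is injective, so $x$ satisfies conditions (a) and (b) of Proposition~\ref{prop:rigid}. An algebraic class of degree $2d-q$ has codimension $d-q/2>d-n$, and so is orthogonal to $x$. Hence $x=0$, and Lemma~\ref{lem:detect} applies.
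\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:l}]
Extend the given models over some $\CO_k[1/N_0]$. The class $c_n$ is a polynomial without constant term in the $\ch_j$, $j\ge1$. We apply Theorem~\ref{thm:vanl} to each geometric component. It gives a finitely generated ring $R$ with $\CO_k[1/N_0]\subset R\subset\CC$, and an integer $N_1\ge1$ which kills $c_n(\bV)$ in $H^{2n}_{\cont}(\mathcal S_{R[1/\ell]},\ZZ_\ell(n))$ for all $\ell$ and all $n\ge 1$.

By the Nullstellensatz there is an $\CO_k$-algebra homomorphism $R\to\CO_{k'}[1/N_2]$, with $k'/k$ finite and $N_0\mid N_2$. We may assume that $\CO_{k'}[1/N_2]$ is \'etale over $\CO_k[1/N_2]$. Pulling back and then taking the trace shows that $N=N_1N_2[k':k]$ has the required property.
\end{proof}

\section{Chern classes of Gau{\ss}--Manin bundles}

Let $\VV=\sum n_i\VV_i$ be a virtual local system on a smooth connected variety $U$. A {\it model} of $\VV$ is a pair $(Y,D)$ with a dominant generically finite morphism $\varphi:Y\setminus D\to U$, such that the $\varphi^*\VV_i$ have unipotent monodromy along $D$. All local systems below have models, by the local monodromy theorem and Kawamata's covering lemma. We call $\VV$ {\it $CH$-trivial} if
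$$\sum n_i\ch(\overline{\varphi^*\VV_i})\in CH^0(Y)$$
for some model.

\begin{lem}\label{lem:triv}
\begin{itemize}
\item[1)] If this condition holds on one model, it holds on all models.
\item[2)] Let $\psi:U'\to U$ be dominant. If $\VV$ is $CH$-trivial, so is $\psi^*\VV$. The converse holds if $\psi$ is generically finite.
\item[3)] $CH$-triviality depends only on the class in the Grothendieck group. It is stable under sums, differences, tensor products, duals and exterior powers, and it holds for local systems with finite monodromy.
\end{itemize}
\end{lem}

\begin{proof}
Let $Y$ be a model of $\VV$ and $Y'$ a model of $\psi^*\VV$. Resolving a component of the fiber product over $U$ gives a pair $Y''$ with morphisms of pairs to $Y$ and to $Y'$, the second of which is surjective and generically finite. Canonical extensions commute with both pullbacks, and $CH(Y')\to CH(Y'')$ is injective. This proves 1) and the first part of 2). If $\psi$ is generically finite, a model of $\psi^*\VV$ is a model of $\VV$. Point 3) is clear on a common model.
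\end{proof}

We use the language of toroidal embeddings (\cite{KKMS73}, \cite[Section~1]{AK00}). Each stratum of a toroidal embedding $(Z,E)$, with boundary $E$, has a cone $\sigma$, of full dimension with respect to a lattice $N_\sigma$. Toroidal morphisms are log smooth. Let $g:(Z,E)\to(Y,D)$ be a projective toroidal morphism to a pair, with general fiber of dimension $r$. The divisor $E$ may have horizontal components. We write $\Omega_g$ for the vector bundle of relative logarithmic differentials, and $g^\circ$ for the map $Z\setminus E\to Y\setminus D$. Consider the condition
\begin{itemize}
\item[$(*)$] $g$ maps every cone onto a cone, and maps the primitive generator of every ray either to $0$ or to the primitive generator of a ray.
\end{itemize}

Assume $(*)$, and let $Z^\circ\subset Z$ be the open set which is the union of the strata with $\dim\sigma=\dim g(\sigma)$. For such a cone, $\sigma\to g(\sigma)$ is an isomorphism which identifies the lattices, because $g(\sigma)$ is a smooth cone. So $g$ is smooth on $Z^\circ$, and $\Omega_g=\Omega^1_{Z^\circ/Y}$ there. The stratum of $\sigma$ meets the fibers in dimension $r-\dim\sigma+\dim g(\sigma)$. Hence $g$ is equidimensional and $Z^\circ$ is dense in every fiber. As $Z$ is Cohen--Macaulay, $g$ is flat with reduced fibers.

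The next lemma is a known case of the logarithmic Riemann--Hilbert correspondence; compare \cite[Section~6]{IKN05}. We recall the reduction to a one-dimensional base.

\begin{lem}\label{lem:logdR}
If $(*)$ holds, then $R^ig^\circ_*\CC$ has unipotent monodromy along $D$, and its canonical extension is $R^ig_*\Omega_g^\bullet$.
\end{lem}

\begin{proof}
A toroidal modification of $Z$ does not change $Rg_*\Omega_g^\bullet$, since logarithmic differentials pull back and toric singularities are rational. Over $Y\setminus D$ we are thus reduced to a smooth family with a relative normal crossings divisor, for which the comparison is \cite[II.6.14]{Del70}.

By flatness, $Rg_*\Omega_g^\bullet$ is a perfect complex whose formation commutes with base change. Let $y\in D$, and let $(C,0)\to(Y,y)$ be a germ of a smooth curve with $C\setminus 0$ mapping to $Y\setminus D$. The family $Z\times_YC$ has normal general fiber and reduced special fiber, so it is normal. It is therefore the fiber product in the category of fine saturated log schemes, and is toroidal over $C$. After replacing $C$ by a ramified cover, it has a toroidal modification which is semistable, with normal crossings total boundary \cite{KKMS73}. For such a family the logarithmic de Rham cohomology is locally free with nilpotent residue \cite[Section~5]{SZ85}.

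It follows that the cohomology of the derived fiber of $Rg_*\Omega_g^\bullet$ at $y$ has the generic dimension in each degree. So the $R^ig_*\Omega_g^\bullet$ are locally free and commute with base change. If $y$ is a general point of a component of $D$, the residue on $C$ is a positive multiple of the residue of the Gau{\ss}--Manin connection along that component. The latter is thus nilpotent.
\end{proof}

\begin{thm}\label{thm:GM}
Let $f:W\to U$ be a morphism of varieties, and let $\LL$ be a rank one local system of finite order on $W$. Shrink $U$ so that the $R^if_!\LL$ are local systems. Then $\sum_i(-1)^iR^if_!\LL$ is $CH$-trivial.
\end{thm}

\begin{proof}
We use induction on the dimension $r$ of the generic fiber; there is nothing to prove if that fiber is empty. The alternating sum is additive for the decomposition of $W$ into an open subset and its complement. By induction we may therefore treat the components of $W$ separately, and replace $W$ by any variety mapping birationally to it. By Lemma~\ref{lem:triv} we may also make generically finite base changes. So we assume that the generic fiber is geometrically integral. Let $m$ be the order of $\LL$.

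\medskip

{\it Step 1: a toroidal model.} By \cite[Thm.~2.1, Prop.~4.4]{AK00}, we may assume that $f=g_0^\circ$, where $g_0:(Z_0,E_0)\to(Y_0,D_0)$ is a projective toroidal morphism from a toroidal embedding without self-intersection to a pair, and $g_0$ maps every cone onto a cone. We keep the horizontal components of $E_0$. For a ray $\rho$ not mapping to $0$, let $v_\rho$ be its primitive generator, and write $g_0(v_\rho)$ as $m_\rho$ times a primitive generator. Choose $e\ge1$ divisible by all the $m\,m_\rho$.

By Kawamata's lemma \cite[Prop.~4.1.12]{Laz04} there is a finite surjective morphism of pairs $(Y,D)\to(Y_0,D_0)$ under which $D_0$ pulls back to $eD$, each component pulling back to $e$ times a smooth divisor. Let $g:(Z,E)\to(Y,D)$ be the base change of $g_0$ in the category of fine saturated log schemes. It is toroidal, and $g^\circ$ is the ordinary base change of $g_0^\circ$. Its cones are those of $Z_0$, with $N_\sigma$ replaced by the inverse image of $eN_{g_0(\sigma)}$. The primitive generator of $\rho$ becomes $(e/m_\rho)v_\rho$. Hence $g$ satisfies $(*)$. Moreover, as $m$ divides $e/m_\rho$, the monodromy of $\LL$ around every vertical component of $E$ is trivial.

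Let $p:\tilde Z\to Z$ be the normalization of $Z$ in the $\mu_m$-torsor over $Z\setminus E$ defined by $\LL$. Locally it is the toric cover which replaces $N_\sigma$ by the kernel of the local monodromy $N_\sigma\to\mu_m$. This kernel contains the primitive generators of the vertical rays. Thus $g\circ p$ is toroidal and satisfies $(*)$, we have $\Omega_{g\circ p}=p^*\Omega_g$, and $p$ is a $\mu_m$-torsor over $Z^\circ$.

Let $\CF\subset p_*\CO_{\tilde Z}$ be the eigensheaf which extends $\LL^\vee\otimes\CO$. Its restriction to $Z^\circ$ is a torsion line bundle. We apply Lemma~\ref{lem:logdR} to $g\circ p$ and take eigenspaces. This gives, in $K_0(Y)$,
\begin{equation}\label{xi}
\xi:=\sum_i(-1)^i\big[\overline{R^ig^\circ_*\LL^\vee}\big]=\sum_j(-1)^jg_*[\CF\otimes\Lambda^j\Omega_g].
\end{equation}
By Poincar\'e duality it suffices to show that $\ch(\xi)\in CH^0(Y)$.

\medskip

{\it Step 2: the top Chern class.} Put $T=\Omega_g^\vee$ and $B=Z\setminus Z^\circ$. We claim that $c_r(T)$ annihilates $CH_*(B)$; compare \cite[Section~4]{EV02}. Each component of $B$ maps to the closure of a stratum of $Z_0$ whose cone satisfies $\dim\sigma>\dim g_0(\sigma)$. Choose a nonzero $v\in N_\sigma$ with $g_0(v)=0$. In each toric chart, $v$ defines a logarithmic vector field which is nowhere zero as a section of $\Omega_{g_0}^\vee$. A change of chart multiplies the monomials by units $w$, and $v(w)/w$ vanishes on the closure of the stratum. So the restrictions of these sections to that closure glue. Since $\Omega_g$ is the pullback of $\Omega_{g_0}$, the bundle $T$ has a nowhere vanishing section on each component of $B$. This proves the claim.

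\medskip

{\it Step 3: Riemann--Roch.} Let $\tau_Z$ be the Riemann--Roch transformation for coherent sheaves on the possibly singular variety $Z$ \cite[Thm.~18.3]{Ful98}. The two classes
$$\tau_Z(\CF)\qquad\text{and}\qquad\td(T)\,g^*\td(T_Y)\cap[Z]$$
agree on $Z^\circ$, so their difference comes from $CH_*(B)$. We also have $\sum_j(-1)^j\ch(\Lambda^j\Omega_g)=c_r(T)\td(T)^{-1}$ by \cite[Ex.~3.2.5]{Ful98}. From \eqref{xi} and Step 2 we obtain
\begin{align*}
\ch(\xi)\td(T_Y)&=g_*\big(c_r(T)\td(T)^{-1}\cap\tau_Z(\CF)\big)\\
&=g_*\big(c_r(T)\cap[Z]\big)\cdot\td(T_Y).
\end{align*}
Hence $\ch(\xi)=g_*(c_r(T)\cap[Z])$, which lies in $CH^0(Y)$.
\end{proof}

\section{Chern classes in the Chow groups}

\subsection{Abelian schemes}

For $n\ge1$ put $\phi_n(t)=(t\frac{d}{dt})^{n-1}\frac{t}{1-t}$. For $t\ne1$ one has
\begin{equation}\label{log}
\log\frac{1-te^x}{1-t}=-\sum_{n\ge1}\phi_n(t)\frac{x^n}{n!}.
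\end{equation}
If $t\neq 1$ is a root of unity, $\phi_n(t)$ is the value at $s=1-n$ of the analytic continuation of $\sum_{k\ge1}t^kk^{-s}$. Let $\psi$ be a primitive Dirichlet character of conductor $c>1$, let $t$ have order $c$, and let $a$ be prime to $c$. Then
\begin{equation}\label{L}
\sum_{b\in(\ZZ/c)^\times}\bar\psi(b)\phi_n(t^{ab})=\psi(a)\Big(\sum_{b}\bar\psi(b)t^b\Big)L(1-n,\psi).
\end{equation}
Similarly, if $t$ has prime order $p$, then
\begin{equation}\label{zeta}
\sum_{b=1}^{p-1}\phi_n(t^b)=(p^n-1)\zeta(1-n).
\end{equation}
The Gau{\ss} sum in \eqref{L} is nonzero. By the functional equation and the non-vanishing of $L(n,\bar\psi)$, the number \eqref{L} is nonzero if $\psi(-1)=(-1)^n$. Likewise \eqref{zeta} is nonzero if $n$ is even.

\begin{prop}\label{prop:ab}
Let $h:A\to U$ be an abelian scheme over a smooth connected variety. Let $\VV\subset R^1h_*\CC$ be an irreducible local subsystem whose monodromy has its traces in an abelian extension of $\QQ$. Then $\VV$ is $CH$-trivial.
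\end{prop}

\begin{proof}
We first produce an automorphism of finite order. The local system $R^1h_*\QQ$ is semisimple, and the center of its endomorphism algebra is of Hodge type $(0,0)$ \cite[Section~4.2]{Del71}. So the $\QQ$-isotypic component $\HH_0$ whose complexification contains $\VV$ is a polarizable variation of Hodge structure. The center $L$ of ${\rm End}(\HH_0)$ is a number field acting on this variation. The image of the group ring $\QQ[\pi_1(U)]$ in the endomorphisms of a fiber of $\HH_0$ is a central simple $L$-algebra, and the character of $\VV$ is the reduced trace followed by an embedding $L\to\CC$. Thus $L$ is isomorphic to the trace field of $\VV$. It therefore embeds in $\QQ(\omega)$, where $\omega$ is a root of unity of some order $m\ge3$.

The polarizable variation $\HH=\HH_0\otimes_L\QQ(\omega)$ has a $\ZZ[\omega]$-stable lattice. By \cite[4.4.3]{Del71} it is the first cohomology of an abelian scheme $A'$ with an action of $\ZZ[\omega]$. Let $\theta$ be the automorphism given by $\omega$, and write
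$$\HH_{\CC}=\bigoplus_{a\in(\ZZ/m)^\times}\HH_a,$$
where $\theta$ acts on $\HH_a$ by $\omega^a$. One of the $\HH_a$ is a positive multiple of $\VV$, so it suffices to show that they are all $CH$-trivial. Averaging a polarization over the powers of $\theta$ shows that $\HH_{-a}\cong\HH_a^\vee$.

For $0<j<m$, the element $1-\omega^j$ divides $m$. So $\langle\theta\rangle$ acts freely on $A'\setminus A'[m]$. We apply Theorem~\ref{thm:GM} to the quotient $W$ and to the local systems defined by the characters of $\langle\theta\rangle$. The cohomology of $A'[m]$ over $U$ has finite monodromy. It follows that each $\theta$-eigenspace of $\sum_i(-1)^i\Lambda^i\HH_{\CC}$ is $CH$-trivial.

Fix a model $Y$ of $\HH$, and let $x_{a,k}$ be the Chern roots of $\overline{\HH}_a$. Let $t=\omega^j\ne1$. We sum the Chern characters of the eigenspaces, each weighted by the eigenvalue of $\theta^j$, and find
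$$\prod_{a,k}(1-t^ae^{x_{a,k}})\in CH^0(Y)_{\CC}.$$
By \eqref{log}, for every $n\ge1$ and every $m$-th root of unity $t\ne1$,
\begin{equation}\label{relation}
\sum_a\phi_n(t^a)\ch_n(\overline{\HH}_a)=0.
\end{equation}

We finish by Fourier inversion, as in \cite{MR18}. For a character $\psi$ of $(\ZZ/m)^\times$ put $y_\psi=\sum_a\psi(a)\ch_n(\overline{\HH}_a)$. If $\psi(-1)\ne(-1)^n$, then $y_\psi=0$ because $\HH_{-a}\cong\HH_a^\vee$. Suppose that $\psi(-1)=(-1)^n$. If $\psi$ has conductor $c>1$, take $t$ of order $c$ and sum the relations \eqref{relation} for the $t^b$, with coefficients $\bar\psi(b)$. By \eqref{L} this gives $y_\psi=0$. If $\psi$ is trivial, then $n$ is even, and we use \eqref{zeta} in the same way for a prime $p$ dividing $m$. So all the $y_\psi$ vanish, and hence so do all the $\ch_n(\overline{\HH}_a)$.
\end{proof}

\subsection{Shimura varieties}

We use the following consequence of the classification of symplectic embeddings by Satake and Deligne \cite[2.3.7--2.3.10]{Del79}. Let $\CG$ be the simply connected cover of the group of a $\QQ$-simple adjoint Shimura datum of type $A$, $B$, $C$ or $D^{\RR}$. There are a symplectic representation $V_0$ of $\CG$ over $\QQ$ and an equivariant holomorphic map from $X^+$ to the Siegel space of $V_0$, such that $V_{0,\CC}$ contains the following representations of {\it each} simple factor of $\CG_{\CC}$:
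\begin{itemize}
\item[(a)] the standard representation, in types $A$ and $C$;
\item[(b)] the spin representation, in type $B$;
\item[(c)] both half-spin representations, in type $D^{\RR}$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:chow}]
By \S\ref{review} and Lemma~\ref{lem:triv}~1), we have to show that $\VV$ is $CH$-trivial on each component of ${}_KS(G,X)$. A component has a finite \'etale cover which is a product of locally symmetric varieties, attached to the $\QQ$-simple factors of the simply connected cover of $G^{\rm der}$. Over $\CC$, an irreducible representation of that cover is a tensor product of representations of its simple factors. By Lemma~\ref{lem:triv} we may thus assume that $S=\Gamma\backslash X^+$, with $\CG$ simply connected and $\QQ$-simple, and that $V$ is a representation of one simple factor $\CG_0$ of $\CG_{\CC}$.

The local system of $V_0$ underlies a polarizable integral variation of Hodge structure of type $(1,0),(0,1)$. So it is the first cohomology of an abelian scheme over $S$ \cite[4.4.3]{Del71}. By Borel's density theorem, irreducible representations of $\CG_{\CC}$ give irreducible local systems. The character of an irreducible representation is defined over the fixed field of the stabilizer of its highest weight, for the Galois action on the Dynkin diagram. By hypothesis, its values on $\Gamma\subset\CG(\QQ)$ lie in an abelian extension of $\QQ$. By Proposition~\ref{prop:ab}, the representations of $\CG_0$ listed in (a), (b), (c) give $CH$-trivial local systems.

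In types $A$ and $C$ the exterior powers of the standard representation generate the representation ring of $\CG_0$, and Lemma~\ref{lem:triv}~3) concludes the proof.

In types $B$ and $D^{\RR}$, let $\Sigma$ be the spin representation, respectively the sum of the half-spin representations, and let $V_{\rm st}$ be the vector representation. The exterior algebra of $V_{\rm st}$ is the sum of two copies, respectively one copy, of $\Sigma\otimes\Sigma$. So it is $CH$-trivial. If the $x_k$ are the Chern roots of $\bV_{\rm st}$, this says that $\prod_k(1+e^{x_k})\in CH^0(\bS)$. By \eqref{log},
$$\phi_n(-1)\ch_n(\bV_{\rm st})=0\qquad(n\ge1).$$
For even $n$ we have $\phi_n(-1)\ne0$, by \eqref{zeta} with $p=2$. For odd $n$ we have $\ch_n(\bV_{\rm st})=0$ by self-duality. Hence $\VV_{\rm st}$ is $CH$-trivial. The representation ring of $\CG_0$ is generated by the exterior powers of $V_{\rm st}$ together with the representations in (b) or (c). We conclude again by Lemma~\ref{lem:triv}~3).
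\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:taut}]
Taking the canonical extension of the associated automorphic bundle is an exact tensor functor on $G$-equivariant bundles on $\hX$ \cite[Section~4]{Har89}. Composed with the Chern character, it gives a ring homomorphism from their rational Grothendieck ring to $CH(\bS)$. By Theorem~\ref{thm:chow} this homomorphism kills $[V]-\dim V$ for every representation $V$ of $G_{\CC}$. By \cite[Prop.~1.8]{EH17} it therefore factors through a homomorphism
$$H^{2*}(\hX,\QQ)=CH(\hX)\to CH(\bS).$$
The latter commutes with the Adams operations, so it is graded and sends Chern classes to Chern classes. It is nonzero in top degree by the proportionality theorem \cite[Thm.~3.2]{Mum77}. It is thus injective, by Poincar\'e duality on $\hX$.
\end{proof}

\begin{rmk}[The remaining cases]\label{rmk:left}
The hypothesis on the Dynkin diagram is used only to separate the constituents of $V_{0,\CC}$ by an automorphism of finite order. To remove it, it would suffice to prove Proposition~\ref{prop:ab} for arbitrary trace fields.

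In type $D^{\mathbb H}$ the symplectic representation contains the vector representation of each simple factor. If the Galois action on the diagram is abelian, the above proof shows that $\VV_{\rm st}$ is $CH$-trivial. Then so is $\Sigma\otimes\Sigma$, and hence $\Sigma$. For each simple factor one class is left, the difference of the Chern characters of the two half-spin bundles. Its square is $\pm\sum_i(-1)^i\ch(\Lambda^i\bV_{\rm st})=0$, but we do not know that the class itself vanishes.

For the other data of type $D$, and for $E_6$ and $E_7$, no abelian scheme is available, and we only have Theorem~\ref{thm:l}.
\end{rmk}

\begin{rmk}[Filtrations on Chow groups]
Assume the standard conjectures, and the existence of a Bloch--Beilinson filtration for smooth projective complex varieties \cite[Conj.~2.1]{Jan94}. The left inverse in the proof of Lemma~\ref{lem:detect} is then algebraic, and that proof applies with the Bloch--Beilinson filtration in place of $F^\bullet$. The induction of Theorem~\ref{thm:vanl} then yields Conjecture~\ref{conj} for all Shimura varieties, with no appeal to Beilinson's conjecture on varieties over number fields.
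\end{rmk}

\end{document}
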